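\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Rae}{\mathbb R_{\mathrm{an},\exp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{The sharp Eyring--Kramers law for arbitrary analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exponentially small eigenvalues of the generator of
\[
dX_t=-A\nabla F(X_t)\,dt+\sqrt{2\beta^{-1}A}\,dW_t,\qquad\beta\to\infty,
\]
in finite or infinite dimension, for a confining real-analytic potential $F$. No condition is placed on the critical points: wells and saddles may be degenerate, non-isolated and singular. We prove that each of these eigenvalues equals $p(\beta)e^{-\beta D}(1+o(1))$, where $D$ is an energy barrier and $p$ is a regularly varying function given by a finite expression in exponentials, logarithms and convergent power series. In particular, the prefactor cannot oscillate. The proof rests on a general theorem: if a family of weights is definable in the o-minimal structure $\Rae$, then so are the small eigenvalues of the weighted Dirichlet integrals, up to an arbitrarily small relative error. The result applies to the stochastic Allen--Cahn and Cahn--Hilliard equations on intervals of any length.
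\end{abstract}

\maketitle

\section{Introduction}

\noindent
This paper concerns the low-temperature spectrum of the reversible dynamics
\begin{equation}\label{eq}
dX_t=-A\nabla F(X_t)\,dt+\sqrt{2\beta^{-1}A}\,dW_t ,
\end{equation}
where $F$ is a potential on a separable Hilbert space $H$, the mobility $A$ is positive and selfadjoint, and $W$ is a cylindrical Brownian motion. For large $\beta$ the process stays near the wells of $F$ for exponentially long times. The rates at which it moves between them are encoded in the exponentially small eigenvalues $\lambda^{(1)}_\beta\le\lambda^{(2)}_\beta\le\cdots$ of the generator.

Suppose that $H=\R^n$, that $A=\mathrm{Id}$, and that $F$ is a Morse function with two minima, the higher one $x_+$ being separated from the lower one by a single saddle $z$. The Eyring--Kramers law states that
\begin{equation}\label{EK}
\lambda_\beta^{(1)}=\frac{\alpha}{2\pi}\sqrt{\frac{\det\nabla^2F(x_+)}{|\det\nabla^2F(z)|}}\;e^{-\beta[F(z)-F(x_+)]}\,(1+o(1)),
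\end{equation}
where $-\alpha$ is the negative eigenvalue of $\nabla^2F(z)$ \cite{BGK,HKN}. Versions for the stochastic Allen--Cahn equation were obtained in \cite{Barret,BG13,BD21}. Brooks and Di Ges\`u \cite{BD26} recently proved \eqref{EK} for a general class of infinite-dimensional systems \eqref{eq}. They require the Hessian to be invertible at every critical point, and for the Cahn--Hilliard equation they obtain the formula for lengths slightly above $\pi$.

At degenerate critical points the prefactor depends on $\beta$, and sharp asymptotics have been found class by class. Berglund and Gentz \cite{BG10} treated nonquadratic saddles, Assal, Bony and Michel \cite{ABM} treated Morse--Bott potentials, and Delande \cite{Delande} treated critical points with a diagonal monomial normal form. Avelin, Julin and Viitasaari \cite{AJV} expressed the capacity of a class of flat saddles through geometric quantities. Wang and Zhu \cite{WZ} allowed singular analytic wells joined by a nondegenerate saddle, in which case logarithms of $\beta$ appear. For a general potential, the exponential rate is known \cite{LNV}, and the prefactor is known to lie between two powers of $\beta$ \cite{HKS,Miclo}. These results leave open whether a sharp law exists in general, or whether the prefactor may oscillate.

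The corresponding question at equilibrium has a classical answer. By resolution of singularities, the Laplace integral of any analytic function has sharp asymptotics \cite{AGV}. An eigenvalue, however, is the value of a variational problem that involves the metric, and blow-ups do not preserve the metric. Our aim is to prove a sharp law for the eigenvalues in the same generality.

\

{\bf Main results.} Theorem~\ref{Th:main} states that for every confining real-analytic $F$, each exponentially small eigenvalue satisfies
\[
\lambda^{(j)}_\beta=p_j(\beta)\,e^{-\beta D_j}\,(1+o(1)).
\]
Here $D_j$ is an energy barrier, and $p_j$ is a regularly varying function that is definable in $\Rae$. This means that $p_j$ is given by a finite formula built from algebraic operations, $\exp$, $\log$ and convergent power series. Any two such functions are asymptotically comparable. Thus the prefactor does not oscillate on any scale, and matching upper and lower bounds of the form $\beta^a(\log\beta)^b$ always improve to an asymptotic formula with a constant. To our knowledge this is new already for polynomial potentials on $\R^n$. Like its counterpart for Laplace integrals, the theorem establishes the form of the asymptotics, and does not give a closed formula for $p_j$.

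Behind it is a statement that has nothing to do with small noise. Consider a definable family of weights $w$ on a ball. Theorem~\ref{Th:approx} says that every function can be replaced by a member of one definable family, almost without increasing $\int|\nabla f|^2w$. The family depends on finitely many parameters, and it works uniformly however the weight degenerates. It follows that small eigenvalues are definable up to any prescribed relative error (Theorem~\ref{Th:eigen}).

The proof is an induction on the dimension. On a cylinder, the induction hypothesis replaces each cross-section by a finite network. Outside a set of bounded length this network changes slowly, and the problem becomes a one-dimensional system, which we solve approximately by finitely many integrations. A ball can be covered by boundedly many cylinders of two kinds: short tubes around curves, and spherical shells in logarithmic polar coordinates.

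Several ingredients come from elsewhere. Proposition~\ref{Prop:int} adapts Rosenlicht's asymptotic integration in Hardy fields of finite rank \cite{Ros}. The definable choice of a worst point in Proposition~\ref{Prop:horizontal} is familiar from the Yomdin--Gromov lemma \cite{PW} and from Lipschitz stratifications \cite{HY}. The basis in Proposition~\ref{Prop:network} comes from Kruskal's algorithm and the elder rule of persistent homology. In Section~\ref{sec4} we use the ground-state argument of \cite{BD26}, a two-scale decomposition as in \cite{GOVW}, and paths as in \cite{HKS}.

\

{\bf Applications.} The theorem covers the stochastic Allen--Cahn and Cahn--Hilliard equations
\begin{align}
dX_t&=\bigl(\Delta X_t-u'(X_t)\bigr)\,dt+\sqrt{2\beta^{-1}}\,dW^{L^2}_t,\label{AC}\\
dX_t&=-\Delta\bigl(\Delta X_t-u'(X_t)\bigr)\,dt+\sqrt{2\beta^{-1}(-\Delta)}\,dW^{L^2}_t\label{CH}
\end{align}
on $(0,\ell)$. The confining polynomial $u$, the length $\ell$ and the conserved mass are arbitrary, and the boundary conditions may be Neumann or periodic. No classification of the stationary solutions is needed.

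\

{\bf Outline of the paper.} Section~\ref{sec2} contains the assumptions and the statements. Theorems~\ref{Th:approx} and~\ref{Th:eigen} are proved in Section~\ref{sec3}, and Theorem~\ref{Th:main} in Section~\ref{sec4}. Section~\ref{sec5} treats \eqref{AC} and \eqref{CH}.

\section{Setting and main results}\label{sec2}

\noindent
We use the framework of \cite{BD26}. Let $(B,H,\gamma)$ be an abstract Wiener space, possibly of finite dimension, let $U\in C^2(B)$, and put
\[
F=\tfrac12\|\cdot\|_H^2+U\quad\text{on }H.
\]
We write $\nabla$ and $\Delta$ for the Cameron--Martin gradient and Laplacian, and set
\[
V_\beta(x)=\frac\beta4\|\nabla U(x)\|_H^2+\frac\beta2\,DU(x)[x]-\frac12\Delta U(x).
\]

\begin{assumption}\label{A1}
The function $U$ is real-analytic and bounded below, and satisfies $\|DU(x)\|+\|D^2U(x)\|\le Ce^{C\|x\|_B^2}$. There is $C_0>0$ such that $V_\beta\ge-C_0\beta$ for all large $\beta$.
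\end{assumption}

\begin{assumption}\label{A2}
There is an orthonormal basis $(e_i)$ of $H$, contained in $B^*\subset H$, such that $Ae_i=a_ie_i$ with $0<a_1\le a_2\le\cdots$.
\end{assumption}

\noindent
Let $\gamma_\beta$ be the image of $\gamma$ under $x\mapsto\beta^{-1/2}x$. The Gibbs measure and the Dirichlet form of \eqref{eq} are
\[
d\mu_\beta=Z_\beta^{-1}e^{-\beta U}d\gamma_\beta,\qquad
\mathcal E_\beta[f]=\frac1\beta\int_B\|\sqrt A\,\nabla f\|_H^2\,d\mu_\beta .
\]
As a core we take the $C_b^\infty$ functions of finitely many coordinates $\langle e_i,x\rangle$. The min--max values of $\mathcal E_\beta$ in $L^2(\mu_\beta)$ are denoted by $0=\lambda_\beta^{(0)}\le\lambda_\beta^{(1)}\le\cdots$.

A \emph{well} is a connected component $K$ of a sublevel set $\{F\le c\}\subset H$ on which $F=c$. We write $F(K)=c$. For two wells, let $h(K,K')$ be the least $c$ such that they lie in the same component of $\{F\le c\}$. The $j$-th barrier is
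\[
D_j=\max_{K_0,\dots,K_j}\ \min_{i\ne l}\ \bigl[h(K_i,K_l)-F(K_i)\bigr],
\]
where the maximum runs over all choices of $j+1$ distinct wells.

\emph{Definable} always means definable, with real parameters, in the structure $\Rae$. This is the real field together with $\exp$ and the restrictions of real-analytic functions to compact cubes. The structure is o-minimal, and every definable function is given piecewise by finite compositions of algebraic operations, $\exp$, $\log$ and restricted analytic functions \cite{DMM}. In particular, a definable function of $\beta$ is eventually $C^1$ and monotone.

\begin{theorem}\label{Th:main}
Under Assumptions~\ref{A1} and~\ref{A2}, the number $k_0$ of wells is finite and non-zero, and $\lambda_\beta^{(k_0)}\ge\beta^{-C}$ for some $C$ and all large $\beta$. For $1\le j<k_0$ we have $D_j>0$, and there is a definable function $p_j$ with $\beta^{-C}\le p_j(\beta)\le\beta^{C}$ for large $\beta$ such that
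\[
\lambda_\beta^{(j)}=p_j(\beta)\,e^{-\beta D_j}\,(1+o(1))\qquad\text{as }\beta\to\infty .
\]
\end{theorem}

\begin{corollary}\label{Cor:main}
Let $1\le i,j<k_0$.
\begin{itemize}
\item[(i)] We have $p_j(\beta)=\beta^{\nu_j}L_j(\beta)$, where $\nu_j\in\R$ and $L_j$ is slowly varying and eventually monotone.
\item[(ii)] For every positive definable $q$, such as $\beta^a(\log\beta)^b(\log\log\beta)^c$, the ratio $\lambda_\beta^{(j)}e^{\beta D_j}/q(\beta)$ converges in $[0,\infty]$.
\item[(iii)] The ratio $\lambda_\beta^{(i)}/\lambda_\beta^{(j)}$ converges in $[0,\infty]$.
\end{itemize}
\end{corollary}

\noindent
Indeed, the definable functions $\beta p_j'/p_j$, $p_j/q$ and $e^{\beta(D_j-D_i)}p_i/p_j$ have limits, and the first limit is finite by the bounds on $p_j$.

\

\noindent
We turn to the finite-dimensional statements. A \emph{definable family} of functions is a definable function of the variable and of a parameter, which ranges over a definable subset of some $\R^N$. A \emph{weight} is a definable family of bounded functions $w\ge0$, where the bound may depend on the parameter. We call it \emph{admissible} if $\{w>0\}$ is non-empty, open and connected, and $1/w$ is locally bounded on this set. For Lipschitz $f$ we put
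\[
\|f\|^2=\int f^2w,\qquad \D(f)=\int|\nabla f|^2w .
\]

\begin{theorem}\label{Th:approx}
Let $w$ be a weight supported in the unit ball of $\R^n$, and let $\eps>0$. There is a definable family of Lipschitz functions with the following property. For every value of the parameter of $w$, and every Lipschitz $f$ with $\D(f)>0$, the family contains a function $v$ with
\[
\D(v)\le(1+\eps)\D(f),\qquad\|v-f\|^2\le\eps\,\D(f).
\]
\end{theorem}

\noindent
For admissible weights the case $\D(f)=0$ is covered by adding the constants to the family.

\begin{theorem}\label{Th:eigen}
Let $w$ be an admissible weight supported in the unit ball of $\R^n$, and let $0=\ell_0\le\ell_1\le\cdots$ be the min--max values of $\D(f)/\|f\|^2$ over Lipschitz functions. For all $j\ge1$ and $\eps>0$ there is a definable function $\tilde\ell$ of the parameter such that
\[
(1-\eps)\,\tilde\ell\le\min\{\ell_j,1\}\le(1+\eps)\,\tilde\ell .
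\]
\end{theorem}

\begin{remark}
(a) Theorem~\ref{Th:eigen} includes indicator functions. It therefore also covers entropic barriers, that is, the small Neumann eigenvalues of a definable family of connected domains in a ball.

(b) If $\dim H<\infty$, the proof of Theorem~\ref{Th:main} uses analyticity only through the definability of $F$ on balls. In this larger class of $C^2$ potentials, the whole scale of definable slowly varying functions is needed. Let $L\to\infty$ be such a function, and take a double well on $\R$ with a nondegenerate maximum. Let the higher minimum be at $0$, with $F$ given near $0$ by $|x|=1/L(1/F)$. This well has mass $(2+o(1))/L(\beta)$, so the prefactor is a constant multiple of $\beta^{-1/2}L(\beta)$.

(c) We do not know whether, for analytic $F$, one can always take $p_j$ to be a constant times a finite product of powers of $\beta,\log\beta,\log\log\beta,\dots$
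\end{remark}

\section{Proof of the approximation theorem}\label{sec3}

\noindent
In this section all definable objects come in definable families. They depend on the parameter of the weight and on further parameters introduced along the way, which we usually suppress. Constants and numbers of pieces do not depend on the parameters, and the word \emph{uniformly} refers to this. We write $a\asymp b$ if $a/b$ is uniformly bounded above and below.

\subsection{Tools from o-minimality}
We freely use cell decomposition, piecewise monotonicity, definable choice and the dimension theory of definable sets \cite{vdD}. We also need three standard consequences.
\begin{itemize}
\item[(O1)] Uniformly bounded definable functions have uniformly bounded variation on lines. In particular, their pointwise gradients are uniformly bounded in $L^1$ of a fixed cube.
\item[(O2)] If $\phi(x,z)$ is definable and continuous in $z$ for each $x$, then it is jointly continuous for $x$ outside a closed definable set with empty interior \cite[Chapter~6]{vdD}.
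\item[(O3)] A definable subset of $[0,1]^j$ with empty interior meets at most $CN^{j-1}$ cubes of the grid of mesh $1/N$ \cite{YC}.
\end{itemize}

Primitives of definable functions need not be definable. The first proposition shows that they are definable up to a small relative error.

\begin{proposition}[Approximate primitives]\label{Prop:int}
Let $g$ be a definable family of locally integrable functions on open intervals, and let $\eps>0$. There is a definable family of continuous functions $G$ such that $|G'-g|\le\eps|g|$ outside finite sets.
\end{proposition}

\begin{proof}
We may ignore continuity. Indeed, $G$ is $C^1$ on boundedly many intervals and has finite one-sided limits at the interior break points, so we can add a constant on each interval. By the compactness theorem it then suffices to prove the following. In an elementary extension of $\Rae$, let $\mathcal K\supset\R$ be the definable closure of a value of the parameter, and let $x\notin\mathcal K$ lie in the domain of $g$. Then some $\mathcal K$-definable $G$ satisfies the inequality at $x$.

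The values $y=\phi(x)$ of $\mathcal K$-definable functions form a field with derivation $y'=\phi'(x)$. In this proof, $y\prec z$ means that $y/z$ is infinitesimal, $y\sim z$ means that $y-z\prec z$, and $y\asymp z$ means that $y/z$ and $z/y$ are finite. We call $y\ne0$ \emph{new} if there is no $c\in\mathcal K$ with $y\asymp c$. If $y\neq0$ is not new, then $y\sim c$ for some $c\in\mathcal K$. We claim that
\begin{equation}\label{new}
u'\prec y'/y\qquad\text{if $u$ is finite and $y$ is new.}
\end{equation}
Otherwise $|u|\le C$ and $0<|y'/y|\le C|u'|$ for some real $C$. These inequalities then hold, with $u$ and $y$ of class $C^1$, on an interval that contains $x$ and a point $\xi\in\mathcal K$. The mean value theorem gives $y(x)\asymp y(\xi)$, a contradiction.

By \cite{DMM}, $g(x)$ lies in the $\R_{\mathrm{an}}$-definable closure $\mathcal F$ of $\mathcal K$ and finitely many elements $z_0=x,z_1,\dots,z_s$. Here $z_i$ is the exponential or the logarithm of an element of the closure of $\mathcal K,z_0,\dots,z_{i-1}$, and we may assume that it does not belong to that closure. By the chain rule, $\mathcal F$ is closed under the derivation. By the valuation inequality for $\R_{\mathrm{an}}$ \cite[Section~3]{DMM}, the group of $\asymp$-classes of $\mathcal F^\times$ has rational rank at most $s+1$ modulo that of $\mathcal K^\times$.

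New elements with $y_1'/y_1\prec\dots\prec y_r'/y_r$ are independent in this quotient. Indeed, a relation $\prod y_i^{n_i}=cu$ with $c\in\mathcal K$ and $u\asymp1$ gives $\sum n_iy_i'/y_i=u'/u\prec y_1'/y_1$ by \eqref{new}, so all $n_i$ vanish.

If $g(x)$ is zero or not new, we take $G=cx$. Otherwise the rank bound provides a new $y\in\mathcal F$ for which the class of $y'/y$ is smallest. Write $g=h\,y'/y$. If $h\sim c\in\mathcal K$, we take $G=c\log|y|$. If $h$ is new, then $u=(y'/y)/(h'/h)$ is finite, and $G=hu$ satisfies $G'=g+hu'\sim g$ by \eqref{new}.
\end{proof}

\noindent
Let $\rho$ be a weight with bounded support in $\R^j$. Applying the proposition to one variable after another gives two facts.
\begin{itemize}
\item[(I)] The integral $\int\rho$ lies within a factor $1\pm\eps$ of a definable function of the parameter. For a signed $\rho$ the error is at most $\eps\int|\rho|$.
\item[(T)] If $\int\rho>0$, there is a definable map $\Psi:(0,1)^j\to\R^j$ that pushes Lebesgue measure to a measure with density at most $(1+\eps)\rho/\int\rho$.
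\end{itemize}
For (T), put $\rho_j=\rho$. Let $G_i$ be an approximate primitive of $\rho_i$ in $x_i$ that vanishes at $-\infty$, and let $\rho_{i-1}$ be its value at $+\infty$. Define $\Psi(\tau)=x$ by solving $G_i/\rho_{i-1}=\tau_i$ for $i=1,\dots,j$. The image measure has density $\prod_i\partial_iG_i/\rho_{i-1}$. Both facts carry over to spheres by using a chart.

\begin{proposition}[Horizontal derivatives]\label{Prop:horizontal}
Let $\phi(x,z)$ be definable and uniformly bounded, where $x$ ranges over an open subset of $\R^k$ and $z$ over a uniformly bounded open set. There is a uniformly bounded definable map $\Theta(x)$ such that, for almost every $(x,z)$ and all $e\in\R^k$,
\[
|D_x\phi(x,z)\,e|\le C\bigl(1+|\nabla_z\phi(x,z)|\bigr)\,|D\Theta(x)\,e| .
\]
\end{proposition}

\begin{proof}
Let $O$ be the open set on which $\phi$ is $C^1$. Put $\xi(x,z)=D_x\phi/(1+|\nabla_z\phi|)$ and $\Gamma_x=\{\xi(x,z):(x,z)\in O\}$. For a definable section $z(x)$ of $O$, the chain rule gives almost everywhere
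\begin{equation}\label{section}
|\xi(x,z(x))\,e|\le|D\Theta_z(x)\,e|,\qquad\Theta_z(x)=\bigl(z(x),\phi(x,z(x))\bigr).
\end{equation}
If $\Gamma_x$ were unbounded for all $x$ in a cube, we could choose a definable family of sections $z_s$ with $|\xi(x,z_s(x))|\ge s$. For large $s$ this contradicts \eqref{section} and (O1). Hence $\Gamma_x$ is bounded for almost every $x$.

Now choose definably a basis of the span of $\Gamma_x$, consisting of elements of $\Gamma_x$, whose volume is at least half the supremum over such bases. By Cramer's rule, all elements of $\Gamma_x$ have coefficients of modulus at most $2$ in this basis. Let $\Theta$ collect the maps $\Theta_z$ of the chosen sections.
\end{proof}

\begin{proposition}[Generic radii]\label{Prop:radii}
Let $S_r\subset\R^k$, $r>0$, be a definable family. Suppose that every line parallel to the first axis meets $S_r$ in a set of length at most $Kr$. There are $\delta>0$ and a definable set $Z\subset\R^k$ of dimension less than $k$, independent of $r$, with the following property. If $r\le\delta\dist(x,Z)$, then $B_{3r'}(x)\cap S_{r'}=\emptyset$ for some $r'\in[r,2r]$.
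\end{proposition}

\begin{proof}
We may assume $K\ge3$. Take a $C^1$ cell decomposition of $\R^k\times(0,\infty)$ that is compatible with $\{(x,r):x\in S_r\}$. Over each open cell of $\R^k$ it is given by the graphs of at most $N$ positive functions $\phi_l$. Put $\eta=(8K\sqrt k\,(N+1))^{-1}$. Subdivide the cells of $\R^k$ so that on each of them, each $\partial_i\phi_l$ stays in one of the sets $(-\infty,-\eta)$, $[-\eta,\eta]$, $(\eta,\infty)$. Let $Z$ be the union of the origin and the cells that are not open.

Let $d=\dist(x,Z)$ and $r\le\delta d$, with $\delta$ small. If $|\partial_i\phi_l|>\eta$ on $B_d(x)$ for some $i$, then positivity gives $\phi_l\ge\eta d/2>2r$ on $B_{d/2}(x)\supset B_{2Kr}(x)$. Otherwise $\phi_l$ oscillates by less than $r/(N+1)$ on $B_{2Kr}(x)$. Thus some $r'\in[r,2r]$ is not a value of any $\phi_l$ on $B_{2Kr}(x)$. This ball is then contained in $S_{r'}$ or disjoint from it, and the first case contradicts the hypothesis.
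\end{proof}

\begin{proposition}[Piecewise Poincar\'e inequality]\label{Prop:poincare}
Let $w$ be a weight on the unit ball or the unit sphere, and let $\eps>0$. There is a definable partition $P_1,\dots,P_m$ such that, for all Lipschitz $f$,
\[
\sum_a\inf_{c\in\R}\int_{P_a}|f-c|^2w\le\eps\,\D(f).
\]
\end{proposition}

\begin{proof}
It suffices to obtain a uniform constant $C$ in place of $\eps$ in the flat case. One then applies this to the family of rescaled restrictions of $w$ to small cubes, using charts on the sphere.

We prove a stronger statement by induction on $n$, the case $n=0$ being trivial. Let $\Omega\subset\R^n$ be definable, open and uniformly bounded. Let $\Theta$ be a uniformly bounded definable map on $\Omega$ whose components include the coordinates. Then there is a definable partition of $\Omega$ such that
\[
\sum_a\inf_c\int_{P_a}|f-c|^2w\le C\int_\Omega\varrho^2w
\]
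whenever $f$ is locally Lipschitz on $\Omega$ and, almost everywhere, $|Df\,e|\le\varrho\,|D\Theta\,e|$ for all $e$.

We may subdivide $\Omega$ and discard null sets. So we may assume that $n$ fixed components of $\Theta$ have the largest Jacobian and define a diffeomorphism. This Jacobian is at least $1$, and by Cramer's rule these components control $|D\Theta\,e|$. Using them as coordinates reduces the statement to $\Theta=\mathrm{id}$ and $\varrho=|\nabla f|$. After a further subdivision and a reflection,
\[
\Omega=\{(x,y):x\in\Omega',\ \xi_-(x)<y<\xi_+(x)\},
\]
and $w$ is positive and non-increasing in $y$.

By Proposition~\ref{Prop:int} there is a definable $G$ with $\partial_yG\asymp w$ and $G(x,\xi_-)=0$. Put $\bar w(x)=G(x,\xi_+)$, and define $Y(x,\tau)$ by $G(x,Y)=\tau\bar w$. For $\tau\le\frac12$, monotonicity of $w$ gives $\bar w\le Cw(x,Y)$, and hence $\partial_\tau Y\le C$. Let
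\[
\bar f(x)=4\int_{1/4}^{1/2}f(x,Y(x,\tau))\,d\tau .
\]
This is an average of $f(x,\cdot)$ with density at most $Cw/\bar w$. For $y<y'$, the Cauchy--Schwarz inequality and monotonicity give
\[
|f(x,y')-f(x,y)|^2w(x,y')\le C\int|\partial_yf|^2w\,dy .
\]
Integrating against $w(x,y)\,dy\,dy'$, we obtain
\begin{equation}\label{fibre}
\int|f-\bar f|^2w\,dy\le C\int|\partial_yf|^2w\,dy .
\end{equation}

Proposition~\ref{Prop:horizontal} provides a map $\Theta'$ on $\Omega'$, which we may take to include the coordinates, such that $|D_xY\,e|\le C|D\Theta'e|$ for $\tau\le\frac12$. By (O2), the functions $Y$ and $\bar f$ are locally Lipschitz once we remove from $\Omega'$ a closed null set that is definable and independent of $f$. We then have $|D\bar f\,e|\le\bar\varrho\,|D\Theta'e|$ with $\bar\varrho^{\,2}\bar w\le C\int|\nabla f|^2w\,dy$. The induction hypothesis for $\bar w$ and $\Theta'$, together with \eqref{fibre}, finishes the proof.
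\end{proof}

\subsection{Analysis in dimension one}
For a compact interval $I$ we write
\[
\theta(t)=e^{-\dist(t,\partial I)},\qquad\zeta_I(t)=\min\{1,\dist(t,\partial I)\}.
\]
The endpoints of $I$ are among the parameters, so its length is not bounded.

\begin{proposition}\label{Prop:ladder}
Let $\omega_t>0$ and $q_t\ge0$ be definable quadratic forms on $\R^m$, continuous in $t\in I$. Suppose that in some basis independent of $t$, both are uniformly comparable to diagonal forms. Put
\[
\mathcal J(g)=\int_I\bigl(\omega_t(g')+q_t(g)\bigr)\,dt .
\]
For every $\eps>0$ there is a definable family of Lipschitz maps that contains, for every Lipschitz $g:I\to\R^m$, a map $\tilde g$ with
\[
\mathcal J(\tilde g)\le(1+\eps)\mathcal J(g),\qquad\int_I\theta\,\omega_t(\tilde g-g)\,dt\le\eps\mathcal J(g).
\]
\end{proposition}

\begin{proof}
We work in the given basis, and let $c_i$ and $b_i$ be the diagonal entries of $\omega_t$ and $q_t$. Proposition~\ref{Prop:int} gives definable coordinates $z_i(t)$ with $z_i'\asymp1/c_i$. With $V_i=b_i/z_i'$ we have
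\begin{equation}\label{diag}
\mathcal J(g)\asymp\sum_i\int\bigl(|\partial_{z_i}g_i|^2+V_ig_i^2\bigr)\,dz_i .
\end{equation}

\emph{Step 1: subdivision.} Note that $\int_I\sqrt\theta\le4$. We divide $I$ into boundedly many intervals $J$ such that $\int_J\sqrt\theta\le\delta$ and, for each $i$, the following hold in the interior of $J$.
\begin{itemize}
\item The function $\sqrt\theta\,c_i$ is monotone.
\item Either $V_i=0$, or $V_i^{-1/2}$ is a $C^1$ function of $z_i$ whose derivative has modulus at most $1$ throughout, or at least $1$ throughout.
\end{itemize}
Let $u$ vanish at both ends of $J$. Use the variable $s$ with $ds=\sqrt\theta\,dt$, and integrate from the end where $\sqrt\theta\,c_i$ is larger. This gives $\int_J\theta c_iu^2\,dt\le\delta^2\int_Jc_i|u'|^2dt$. So for small $\delta$ the second assertion follows from the first, provided that $\tilde g=g$ at the division points.

It remains to approximate, on one interval $J$, the minimum of $\mathcal J$ with the boundary values of $g$. We may assume that $g$ is not constant on $J$. In Steps 2 and 3 we treat one component, drop the index $i$, and use the coordinate $z\in[z_-,z_+]$.

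\emph{Step 2: a first guess.} If $(z_+-z_-)\int V\le1$, let $h^0$ be the affine interpolant of the boundary values. Then $\int|\partial h^0|^2\le\int|\partial g|^2$ and $\int V(h^0-g)^2\le\int|\partial g|^2$.

Otherwise choose $l$ with $l\int_{z_-}^{z_-+l}V=1$. Averaging against $lV\,dz$ on $[z_-,z_-+l]$ gives
\[
g(z_-)^2\le2l\int\bigl(|\partial g|^2+Vg^2\bigr).
\]
The function $g(z_-)(1-(z-z_-)/l)_+$ has energy at most $2g(z_-)^2/l$. Let $h^0$ be the sum of this function and its analogue at $z_+$.

In both cases we obtain a map $h^0$ with the right boundary values and with $\mathcal J(h^0)\le C\mathcal J(g)$. It belongs to a definable family, with the boundary values and the lengths $l$ as new parameters.

\emph{Step 3: functions with zero boundary values.} Let $d$ be the distance to $\{z_-,z_+\}$. Put $\lambda=\min\{d,V^{-1/2}\}$ if $V^{-1/2}$ is $1$-Lipschitz, and $\lambda=d$ otherwise. In the latter case $V\le d^{-2}$. In both cases $\lambda$ is $1$-Lipschitz. For $h\in H_0^1$, Hardy's inequality and an integration by parts give
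\[
\int\bigl(|\partial h|^2+Vh^2\bigr)\asymp\int\Bigl(|\partial h|^2+\frac{4+2\,\partial\lambda}{\lambda^2}\,h^2\Bigr)=\int\Bigl|\partial h+\frac{2h}\lambda\Bigr|^2 .
\]
Let $\tau$ be an approximate primitive of $1/\lambda$ with a small fixed relative error. Then $h\mapsto\partial h+2(\partial\tau)h$ is uniformly bounded above and below as a map from $H_0^1$, normed by $\|\partial h\|_2$, to $L^2$. It is onto, because $e^{2\tau}\notin L^2$. Its inverse $T$ and the adjoint of $T$ are
\[
T\xi(z)=e^{-2\tau(z)}\int_{z_-}^ze^{2\tau}\xi,\qquad T^*\eta(z)=e^{2\tau(z)}\int_z^{z_+}e^{-2\tau}\eta ,
\]
and $\|T^*\eta\|_2\le C\|\lambda\eta\|_2$. Proposition~\ref{Prop:int} has two consequences for every $\delta'>0$.
\begin{itemize}
\item If $\xi\in L^2$ is definable, there is a definable $\tilde\xi$ with $|\tilde\xi-\xi|\le\delta'|\xi|$ such that $T\tilde\xi$ is definable.
\item If $\eta$ is definable and $\lambda\eta\in L^2$, then $T^*\eta$ differs from a definable function by at most $\delta'\,T^*|\eta|$.
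\end{itemize}

\emph{Step 4: gradient descent.} We minimize $\xi\mapsto\mathcal J(h^0+T\xi)$ on $\bigoplus_iL^2(dz_i)$. By \eqref{diag} and Step 3, the Hessian of this functional is uniformly bounded above and below. Hence gradient descent with a fixed step size contracts at a uniform rate. Started from $\xi=0$, it comes within $\eps\mathcal J(g)/4$ of the minimum after a bounded number of steps.

Suppose that $h=h^0+T\xi$ is definable. The first variation of $\mathcal J$ at $h$ has the form
\[
k\mapsto\sum_i\int\bigl(\alpha_i\,\partial k_i+\alpha_i^*k_i/\lambda_i\bigr)\,dz_i ,
\]
where $\alpha_i$ and $\alpha_i^*$ are definable, with $L^2$ norms at most $C\mathcal J(h)^{1/2}$. Since $\partial T\xi=\xi-2(\partial\tau)T\xi$, the gradient has components $\alpha_i+T^*(\alpha_i^*/\lambda_i-2(\partial\tau_i)\alpha_i)$. By Step 3 we can therefore perform the next step with an error of at most $C\delta'\mathcal J(h)^{1/2}$, in such a way that $h$ remains definable.

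For small $\delta'$ we end with a definable $h\in H^1$ such that $\mathcal J(h)\le(1+\eps/2)\mathcal J(g)$. Its derivative may be unbounded near boundedly many points. We replace $h$ by an affine map on short intervals around these points, with their length as a further parameter.
\end{proof}

\subsection{Analysis on cylinders}
In this subsection $\Sigma$ is the closed unit ball of $\R^j$ or the sphere $\mathbb S^j$, where $j\ge1$, and \emph{we assume Theorem~\ref{Th:approx} in dimension $j$}. For $0\le\zeta\le1$ and $0<\eta\le1$ we have the pointwise inequality
\begin{equation}\label{glue}
\bigl|\nabla\bigl(f+\zeta(v-f)\bigr)\bigr|^2\le(1+\eta)\bigl(\zeta|\nabla v|^2+(1-\zeta)|\nabla f|^2\bigr)+\frac2\eta\,|\nabla\zeta|^2|v-f|^2 .
\end{equation}

The theorem then also holds for admissible weights $w$ on $\mathbb S^j$. Indeed, let $\zeta$ be a definable cutoff that equals $1$ on a hemisphere, is positive exactly on a larger open cap, and satisfies $|\nabla\zeta|^2\le C\zeta$. Stereographic projection is conformal, so the theorem applies to $\zeta w$ and gives a function $v$. Replace $f$ by $f+\zeta(v-f)$, use \eqref{glue} with $\eta=\sqrt\eps$, and repeat this for the opposite hemisphere.

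The next proposition replaces a weight on $\Sigma$ by a finite network.

\begin{proposition}\label{Prop:network}
Let $w$ be an admissible weight on $\Sigma$, and let $0<\eps<\frac12$. There are the following definable data: a partition $P_1,\dots,P_m$ of $\Sigma$, a form $\omega(g)=\sum\omega_ag_a^2$ with $\omega_a>0$, a quadratic form $q$ on $\R^m$, a basis of $\R^m$ consisting of indicator vectors $1_{S_a}$, and Lipschitz functions $\chi_a:\Sigma\to[0,1]$. For $g=\sum\alpha_a1_{S_a}$ put
\[
\hat g=\sum_ag_a1_{P_a},\qquad\Phi g=\sum_a\alpha_a\chi_a .
\]
These data have the following properties, where the constants in {\rm(c)} depend on $\eps$.
\begin{itemize}
\item[(a)] We have $(1-\eps)\omega(g)\le\|\hat g\|^2\le\omega(g)$, and
\[
\|\Phi g\|^2\le(1+\eps)\omega(g),\qquad\D(\Phi g)+\eps^{-1}\|\Phi g-\hat g\|^2\le q(g).
\]
\item[(b)] Let $f$ be Lipschitz and $g_a=\int f\,d\nu_a$, where $\nu_a$ is a probability measure with density at most $2w1_{P_a}/\omega_a$. Then $\|f-\hat g\|^2\le\eps\D(f)$ and $q(g)\le(1+\eps)\D(f)$.
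\item[(c)] The forms $\omega$ and $q$ are uniformly comparable to diagonal forms in the coordinates $\alpha_a$, and
\[
\sum_a\alpha_a^2\Bigl(\D(\chi_a)+\int_{\{0<\chi_a<1\}}w\Bigr)\le Cq(g).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Take the partition of Proposition~\ref{Prop:poincare} with constant $\eps^2/12$. By merging pieces of zero mass into others and subdividing, we may assume that there are exactly $m$ pieces, all of positive mass. Fact (I) gives numbers $\omega_a$ that satisfy the first part of (a). Put
\[
J(\phi,g)=\D(\phi)+\eps^{-1}\|\phi-\hat g\|^2,\qquad Q(g)=\inf_\phi J(\phi,g).
\]
In the situation of (b) we have $\|f-\hat g\|^2\le\frac14\eps^2\D(f)$, and hence
\begin{equation}\label{Qf}
Q(g)\le J(f,g)\le(1+\eps/4)\D(f).
\end{equation}

Let $\iota\phi=(\nabla\phi,\eps^{-1/2}\phi)$, an element of the vector-valued space $L^2(w)$. Let $\Pi g$ be the orthogonal projection of $(0,\eps^{-1/2}\hat g)$ onto the closure of the range of $\iota$. Then $Q$ is a quadratic form, and
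\begin{equation}\label{pyth}
J(\phi,g)=Q(g)+\|\iota\phi-\Pi g\|^2,\qquad Q(g)+\|\Pi g\|^2=\eps^{-1}\|\hat g\|^2 .
\end{equation}
Since $Q(|g|)\le Q(g)$ and $Q$ vanishes on constants, $Q(g)=\sum_{a<b}c_{ab}(g_a-g_b)^2$ with $c_{ab}\ge0$. If $Q(g)=0$, then $\hat g$ has zero distributional gradient on $\{w>0\}$, so $g$ is constant.

Let $\delta>0$. By Theorem~\ref{Th:approx}, the infimum defining $Q(g)$ is attained up to a factor $1+\delta$ within a definable family. By (I) and definable choice we can select such approximate minimizers definably, and $Q$ is comparable to a definable function.

We now construct the basis. Start from the partition of $\{1,\dots,m\}$ into singletons. Go through the pairs in order of decreasing $c_{ab}$, and merge the classes of $a$ and $b$ whenever they differ. The \emph{leader} of a class is its element with largest $\omega_a$, with ties broken in a fixed order. Suppose that two classes with leaders $a$ and $b$ merge, and that $b$ remains a leader. Then we let $S_a$ be the class of $a$ before the merger, and put $\alpha_a=g_a-g_b$. For the last leader we put $S_a=\{1,\dots,m\}$ and $\alpha_a=g_a$. By telescoping, $g=\sum\alpha_a1_{S_a}$.

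If the merger was caused by a pair with coefficient $c$, then every pair leaving $S_a$ has coefficient at most $c$. Moreover, $a$ and $b$ are joined by a chain of pairs with coefficients at least $c$. Since also $\omega(1_{S_a})\le m\omega_a\le m\omega_b$, we obtain
\begin{equation}\label{basis}
\alpha_a^2\,Q(1_{S_a})\le C_mQ(g),\qquad\alpha_a^2\,\omega(1_{S_a})\le C_m\omega(g).
\end{equation}
So $Q$ and $\omega$ are comparable to their diagonal parts. As $Q$ is comparable to a definable function, a basis of indicator vectors satisfying \eqref{basis}, with a larger $C_m$, can be chosen definably.

If $1_{S_a}$ is constant, put $\chi_a=1$. Otherwise let $\phi_a$ be a definable approximate minimizer for $1_{S_a}$, and let $\chi_a$ be the truncation of $(\phi_a-\delta)/(1-2\delta)$ to $[0,1]$. This operation fixes $0$ and $1$ and has Lipschitz constant $(1-2\delta)^{-1}$. Also, $|\phi_a-\hat1_{S_a}|\ge\delta$ wherever $0<\chi_a<1$. Hence
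\begin{equation}\label{chi}
J(\chi_a,1_{S_a})\le(1+C\delta)Q(1_{S_a}),\qquad\int_{\{0<\chi_a<1\}}w\le C\delta^{-2}Q(1_{S_a}).
\end{equation}

By \eqref{pyth}, \eqref{basis} and \eqref{chi} we have $\|\iota\Phi g-\Pi g\|^2\le C_m\delta\,Q(g)$. For small $\delta$, \eqref{pyth} now gives $\|\Phi g\|^2\le(1+\eps)\|\hat g\|^2$ and
\[
Q(g)\le J(\Phi g,g)\le(1+\eps/8)Q(g).
\]
Using (I), approximate the matrix of $J(\Phi g,g)$ in the coordinates $\alpha_a$, with errors at most $\delta\,Q(1_{S_a})^{1/2}Q(1_{S_b})^{1/2}$ in the entries. Multiply the result by $1+\eps/8$. By \eqref{basis}, for small $\delta$ this gives a definable form $q$ with $J(\Phi g,g)\le q(g)\le(1+\eps/2)Q(g)$. Now (a) holds, (b) follows from \eqref{Qf}, and (c) follows from \eqref{basis} and \eqref{chi}.
\end{proof}

\begin{proposition}\label{Prop:cylinder}
Let $w(t,\cdot)$ be an admissible weight on $\Sigma$, with $t\in\R$ among its parameters, and let $\eps>0$. There are a definable set $S\subset\R$ of uniformly bounded length and a definable family of Lipschitz functions with the following property. For every compact interval $I$ disjoint from $S$, and every Lipschitz $f$ on $I\times\Sigma$, the family contains a function $v$ with
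\[
\int_{I\times\Sigma}\zeta_I|\nabla v|^2w\le\int_{I\times\Sigma}(\zeta_I+\eps)|\nabla f|^2w,\qquad
\int_{I\times\Sigma}\theta\,|v-f|^2w\le\eps\int_{I\times\Sigma}|\nabla f|^2w .
\]
\end{proposition}

\begin{proof}
It suffices to prove this with $\eps$ replaced by an absolute multiple of $\eps$, which we denote by $O(\eps)$. We write $z$ for the variable in $\Sigma$ and $\|\cdot\|_t$ for the norm of $L^2(w(t,\cdot))$. Apply Proposition~\ref{Prop:network} to $w(t,\cdot)$.

Let $\Psi_a(t,\cdot):(0,1)^j\to\Sigma$ be the map given by (T) for $w(t,\cdot)1_{P_a}$. By (O1), the set of $\tau$ at which this map is not $C^1$ or has derivative larger than $\Lambda$ has measure at most $C/\Lambda$. A grid cube that meets this set either lies inside it or meets its boundary. By (O3) we can thus fix $\Lambda$ and a grid with the following property. The union $T_a(t)$ of the closed grid cubes on which $\Psi_a(t,\cdot)$ is $C^1$, with derivative at most $\Lambda$, has measure at least $1-\eps$.

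Let $\Theta(t)$ collect the maps given by Proposition~\ref{Prop:horizontal} for the $\chi_a$ and for the components of the $\Psi_a$. Let $S$ be the set where $|\Theta'|>\delta$. By (O1) its length is at most $C/\delta$. We add boundedly many points to $S$ so that, on each interval of the complement:
\begin{itemize}
\item the sets $S_a$ and $T_a$ are constant;
\item $\omega_t$, $q_t$ and the Lipschitz constants of $\chi_a(t,\cdot)$ are continuous;
\item $\chi_a$ and the restriction of $\Psi_a$ to $T_a$ are jointly continuous.
\end{itemize}
The last point uses (O2). On $I$ these maps are then jointly Lipschitz, and almost everywhere
\begin{equation}\label{slow}
|\partial_t\Psi_a|\le C\delta(1+\Lambda)\ \text{ on }T_a,\qquad
|\partial_t\chi_a|\le C\delta\bigl(1_{\{0<\chi_a<1\}}+|\nabla_z\chi_a|\bigr).
\end{equation}
We choose $\delta$ small in terms of all the preceding constants.

Given $f$, let $g_a(t)$ be the mean of $f(t,\Psi_a(t,\tau))$ over $\tau\in T_a$. This is an average of $f(t,\cdot)$ with density at most $(1+O(\eps))w1_{P_a}/\omega_a$. The chain rule, Jensen's inequality and \eqref{slow} give
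\[
\omega_t(g')^{1/2}\le(1+O(\eps))\|\partial_tf\|_t+\eps\|\nabla_zf\|_t .
\]
Together with property (b), this yields for almost every $t\in I$
\begin{equation}\label{down}
\omega_t(g')+q_t(g)\le(1+O(\eps))\|\nabla f\|_t^2 .
\end{equation}

Conversely, let $\tilde g=\sum\tilde\alpha_a1_{S_a}$ be Lipschitz on $I$, and put $v(t,\cdot)=\Phi_t\tilde g(t)$. Then $\partial_tv=\Phi_t\tilde g'+\sum\tilde\alpha_a\partial_t\chi_a$. By \eqref{slow} and (c), the sum has norm at most $\eps\,q_t(\tilde g)^{1/2}$. Hence (a) gives
\begin{equation}\label{up}
\|\nabla v\|_t^2\le(1+O(\eps))\bigl(\omega_t(\tilde g')+q_t(\tilde g)\bigr).
\end{equation}
Writing $v-f=\Phi(\tilde g-g)+(\Phi g-\hat g)+(\hat g-f)$, we also get from (a) and (b)
\begin{equation}\label{close}
\|v-f\|_t^2\le6\,\omega_t(\tilde g-g)+O(\eps)\|\nabla f\|_t^2 .
\end{equation}
Finally, choose $\tilde g$ by Proposition~\ref{Prop:ladder}, applied with accuracy $\eps^2$ to the forms $(\zeta_I+\eps)\omega_t$ and $(\zeta_I+\eps)q_t$. The claim follows from \eqref{down}, \eqref{up} and \eqref{close}.
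\end{proof}

\subsection{Gluing of the cylinders}

\begin{proof}[Proof of Theorem~\ref{Th:approx}]
We may assume that $f$ has compact support. We add to $w$ a positive constant on all of $\R^n$, which we treat as a new parameter. Since $\D(f)>0$, we can take it so small that $\D(f)$ grows by at most a factor $1+\eps$. It suffices to approximate $f$, for the new weight, by a function that agrees on the unit ball with a member of a definable family.

For $n=1$, divide $[-1,1]$ into short intervals on which $w$ is monotone. On each of them, interpolate the boundary values of $f$ by an affine function of an approximate primitive of $1/w$. The energy bound follows from the Cauchy--Schwarz inequality, and the $L^2$ bound follows as in Step 1 of Proposition~\ref{Prop:ladder}. From now on let $n\ge2$, and assume the theorem in dimension $n-1$.

A \emph{replacement} is an operation $f\mapsto\tilde f=f+\zeta(v-f)$, where $v$ and $0\le\zeta\le1$ are taken from fixed definable families of Lipschitz functions. We say that it \emph{treats} the set $\{\zeta=1\}$. It has \emph{accuracy $\eps$ on} a set $N$ if $\zeta$ vanishes outside $N$ and
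\[
\D(\tilde f)\le\D(f)+\eps\int_N|\nabla f|^2w,\qquad\|\tilde f-f\|^2\le\eps\int_N|\nabla f|^2w .
\]
Replacements on disjoint sets $N$ can be performed together, with the same accuracy. After boundedly many replacements, the result agrees on the treated sets with a member of a definable family, namely with the result of the same operations applied to $0$. So we have to treat the closed unit ball, which we call $Z^n$.

\emph{Step 1: tubes.} We construct compact definable sets $Z^n\supset\dots\supset Z^0\ni0$ with $\dim Z^k\le k$, and a small $\delta>0$, such that the following holds for $1\le k\le n$.
\begin{itemize}
\item[$(*)$] If $x\in Z^k$ and $0<r\le\delta\dist(x,Z^{k-1})$, then $B_r(x)$ can be treated with accuracy $\eps$ on $B_{24r}(x)$.
\end{itemize}

Let $Z^k$ be given. Up to a set of dimension less than $k$, which we put into $Z^{k-1}$, it is a finite union of $C^2$ graphs of uniformly bounded slope over open subsets $\Omega$ of coordinate $k$-planes. Let $M:\Omega\to\R^n$ parametrize one of these graphs. Regard $x_2,\dots,x_k$ and $r>0$ as parameters, and consider the curve $x_1\mapsto M(x)$, whose speed is at least $1$.

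Let $\eps_1>0$. By Proposition~\ref{Prop:int} the curve has a definable parameter $t$ such that $r\,dt/dx_1$ is within a factor $1\pm\eps_1$ of the speed. Choose definable orthogonal matrices $R(t)$ whose first column is the unit tangent. For $z$ in the unit ball $\Sigma$ of $\R^{n-1}$, put
\[
\Xi(t,z)=M(x)+rR(t)(0,z).
\]
Let $\zeta_0$ be a definable cutoff that equals $1$ for $|z|\le\frac12$, is positive exactly for $|z|<1$, and satisfies $|\nabla\zeta_0|^2\le C\zeta_0$. Apply Proposition~\ref{Prop:cylinder}, with accuracy $\eps_1$, to the weight $\zeta_0(z)\,w(\Xi(t,z))$, which we take to be $\zeta_0$ where the curve is not defined.

Let $S_r$ be the set of $x\in\Omega$ at which $t$ lies in the exceptional set of that proposition, or $t$ or $R$ fails to be $C^1$, or $|R'(t)|>\eps_1$. By (O1), Proposition~\ref{Prop:radii} applies to $S_r$ and gives a set $Z$. We put into $Z^{k-1}$ the part of the closure of the graph that lies over $\overline Z\cup\partial\Omega$.

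Suppose that $r\le4\delta\dist(M(x),Z^{k-1})$. Since the slope is bounded, for small $\delta$ there is $r'\in[r,2r]$ with $B_{3r'}(x)\subset\Omega\setminus S_{r'}$. Use the parameter $r'$, let $t_0$ correspond to $x$, and let $I=[t_0-2,t_0+2]$. On $I\times\Sigma$ we have
\[
D\Xi=r'\bigl(R(t_0)+O(\eps_1)\bigr).
\]
Thus $\Xi$ is an embedding, and it is a similarity up to a distortion $1+O(\eps_1)$. Its image lies in $B_{6r}(M(x))$, and the image of $\{\zeta_I\zeta_0=1\}$ contains $B_{r/4}(M(x))$.

Take $\zeta=\zeta_I\zeta_0$, and take $v$ from Proposition~\ref{Prop:cylinder}. By \eqref{glue} with $\eta=\sqrt{\eps_1}$, this replacement has accuracy $C\sqrt{\eps_1}$, where $C$ depends only on $n$. Choosing $\eps_1$ small and writing $4r$ for $r$, we obtain $(*)$.

\emph{Step 2: balls away from $Z^0$.} Let $d(y)=\dist(y,Z^0)$ and $c_k=(\delta/8)^k$. For $y\in Z^n\setminus Z^0$, let $k$ be the smallest index with $\dist(y,Z^k)<c_kd(y)/4$. Then $1\le k\le n$, and a nearest point $x\in Z^k$ satisfies
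\[
\dist(x,Z^{k-1})\ge(c_{k-1}-c_k)\,d(y)/4\ge c_kd(y)/\delta .
\]
Put $r(y)=c_kd(y)$. By $(*)$, the ball $B_{r(y)/2}(y)$ can be treated with accuracy $\eps$ on $B_{25r(y)}(y)$. We call $k$ the \emph{type} of $y$.

\emph{Step 3: shells around $Z^0$.} Let $N_0$ bound the cardinality of $Z^0$. First make $f$ constant on the balls $B_{r_0}(x)$, $x\in Z^0$, by replacements with $v=f(x)$. Since $f$ is Lipschitz and $w$ is bounded, the errors tend to zero with $r_0$. We take $r_0$ small and regard it as a new parameter.

For $x\in Z^0$, the coordinates $y=x+e^tz$ turn $\D$ into the Dirichlet integral on $\R\times\mathbb S^{n-1}$ with weight $e^{(n-2)t}w(x+e^tz)$. Apply Proposition~\ref{Prop:cylinder} to this weight, and let $S^x$ be the exceptional set. In each component of $[\log r_0,0]\setminus S^x$ of length at least $4$, let $I$ be the set of points at distance at least $1$ from the ends. Perform the replacement with $\zeta=\zeta_I$.

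On $I$ we have $|\zeta_I'|^2\le e\theta$ and $e^{2t}\le\theta$. By \eqref{glue} we can therefore give these replacements accuracy $\eps/N_0^2$. For fixed $x$ they act on disjoint shells. We perform them for one point $x\in Z^0$ after another.

\emph{Step 4: the remaining points.} Let $y\in Z^n$ be untreated, and let $x\in Z^0$ be nearest to $y$. Then $\log d(y)$ lies within distance $2$ of $S^x\cup\{\log r_0,0\}$. This set has bounded length and boundedly many components. Hence the untreated points lie in boundedly many sets of the form $\{y:s\le|y-x|=d(y)\le2s\}$.

For each $k$, choose a maximal set of untreated points of type $k$ such that the balls $B_{r(y)/20}(y)$ are disjoint. The number of these points is bounded. Since $d$ is $1$-Lipschitz and $\delta$ is small, the balls $B_{r(y)/2}(y)$ cover all untreated points of type $k$. For the same reason, the balls $B_{25r(y)}(y)$ can be split into $C_n$ disjoint families, where $C_n$ depends only on $n$. Thus $nC_n$ rounds of replacements of accuracy $\eps$ treat all remaining points.

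The final function satisfies both inequalities of the theorem with $C\eps$ in place of $\eps$, where $C$ depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:eigen}]
Proposition~\ref{Prop:network} is now available in every dimension. Let $\ell_0'\le\dots\le\ell_{m-1}'$ be the eigenvalues of $q$ relative to $\omega$, and put $\ell_j'=\infty$ for $j\ge m$. They are definable, and they are positive for $j\ge1$. Apply the min--max principle to the linear map $\Phi$, using (a), and to the map that sends $f$ to its $w$-averages on the $P_a$, using (b). This gives
\[
\ell_j^{-1/2}\ge(1-\eps)(\ell_j')^{-1/2}-\sqrt\eps,\qquad(\ell_j')^{-1/2}\ge(1-\eps)\ell_j^{-1/2}-\sqrt\eps .
\]
Hence $\min\{\ell_j,1\}=(1+O(\sqrt\eps))\min\{\ell_j',1\}$.
\end{proof}

\section{Exact asymptotics}\label{sec4}

\noindent
We fix a small $\eps>0$ and compare $\mathcal E_\beta$, up to a factor $1+O(\eps)$, with a weighted Dirichlet integral in finite dimension. Constants $C$ may depend on $\eps$, while those in $O(\eps)$ are absolute. For standard facts on Gaussian measures we refer to \cite{Bog}.

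We begin with a tail estimate. For $f$ in the core, put $g=Z_\beta^{-1/2}fe^{-\beta U/2}$. For large $\beta$, Gaussian integration by parts gives the ground-state identity of \cite{BD26},
\[
\frac1\beta\int\|\nabla f\|_H^2\,d\mu_\beta=\int\Bigl(\frac1\beta\|\nabla g\|_H^2+V_\beta g^2\Bigr)d\gamma_\beta .
\]
We combine it with the logarithmic Sobolev inequality $\operatorname{Ent}_{\gamma_\beta}(g^2)\le\frac2\beta\int\|\nabla g\|_H^2d\gamma_\beta$ and with the entropy inequality for the function $2N\beta1_{O^c}$. For every open $O\subset B$ we get
\[
N\beta\int_{O^c}f^2d\mu_\beta\le\frac{\mathcal E_\beta[f]}{a_1}+\Bigl(C_0\beta+\frac12\log\bigl(1+e^{2N\beta}\gamma_\beta(O^c)\bigr)\Bigr)\int f^2d\mu_\beta .
\]
Take $N=2C_0/\eps$ and $R_0^2=6N$. If $O$ contains $\{\|x\|_H\le R_0\}$, the large deviation principle for $\gamma_\beta$ gives $\gamma_\beta(O^c)\le e^{-2N\beta}$ for large $\beta$. Then
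\begin{equation}\label{tail}
\int_{O^c}f^2d\mu_\beta\le\mathcal E_\beta[f]+\eps\int f^2d\mu_\beta .
\end{equation}
Letting $\beta\to\infty$ in $V_\beta\ge-C_0\beta$ gives $\|\nabla F(x)\|_H^2\ge\|x\|_H^2-4C_0$. So all critical points satisfy $\|x\|_H\le R_0$. We put
\[
E_*=\sup_{\|x\|_H\le R_0+1}F(x),\qquad M=E_*+3+2(E_*+1-\inf F),
\]
and we fix $R_1$ with $\frac12R_1^2+\inf U>M$.

\

\noindent
Let $\pi$ be the projection of $B$ onto the span of $e_1,\dots,e_n$, which we identify with $\R^n$. We write $x=y+z$ with $y=\pi x$. Let $\mathcal Z$ be the open unit ball of $\ker\pi\subset B$, and let $\gamma^\perp$ be the law of $z$ under $\gamma$. Let $\sigma$ be the supremum of $\|z\|_B$ over the unit ball of $H\cap\ker\pi$.

As $n$ increases, $\sigma\to0$ because the embedding of $H$ is compact, and $\int\|z\|_Bd\gamma^\perp\to0$ by the It\^o--Nisio theorem. By Gaussian concentration, $\int e^{c\|z\|_B^2}d\gamma^\perp\to1$ for every $c\in\R$. For $|y|\le R_1$ and $z\in\mathcal Z$ we have $\|D^2U(y+z)\|\le C_2$, with $C_2$ independent of $n$. We take $n$ large in terms of the constants chosen so far. If $\dim H<\infty$, we simply take $n=\dim H$.

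For $|y|\le R_1$ let
\[
F_0(y)=\min_{z\in H\cap\ker\pi}F(y+z).
\]
The minimizers are bounded in $H$ independently of $n$, so they satisfy $\|z\|_B\le\frac12$. On $\mathcal Z\cap H$, the Hessian of $F$ in $z$ is at least $1-C_2\sigma^2\ge\frac12$. Hence the minimizer $z(y)$ is unique, and by the implicit function theorem $z$ and $F_0$ are analytic.

For $c\le M$, the set $\{F\le c\}$ has convex fibers over $\{F_0\le c\}$. Therefore $F$ and $F_0$ have corresponding wells, with the same heights $h(K,K')$. The function $F_0$ has finitely many critical values, all at most $E_*$. So $1\le k_0<\infty$, and $D_j>0$ for $1\le j<k_0$. Every component of a sublevel set contains a well, and all wells lie in the ball $\{|y|\le R_0\}\subset\{F_0\le E_*\}$. Thus $h(K,K')\le E_*$, and $\Omega=\{F_0<M\}$ is a connected smooth domain.

Let $w=e^{-\beta F_0}1_\Omega$. In this section we write $\D(\phi)=\int|\sqrt A\nabla\phi|^2w$, and $\ell_j$ denotes the min--max values of $\D(\phi)/\|\phi\|^2$.

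\begin{proposition}\label{Prop:rough}
For large $\beta$ we have $\ell_{k_0}\ge\beta^{-C}$, and $\beta^{-C}\le\ell_je^{\beta D_j}\le\beta^C$ for $1\le j<k_0$. Moreover,
\begin{equation}\label{outer}
\int_{\{F_0\ge M-1\}}\phi^2w\le C\beta^{-2}\D(\phi)+Ce^{-\beta(E_*+1-\inf F)}\|\phi\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi(s)=s$ or $\psi(s)=\max\{s,(s+M-1)/2\}$, and put $w'=e^{-\beta\psi(F_0)}1_\Omega\le w$. Let $u$ vanish on $\{F_0\le E_*+1\}$. The field $u^2w'\nabla F_0/|\nabla F_0|^2$ has non-negative flux through $\partial\Omega$. Since $\psi'\ge\frac12$, the divergence theorem gives $\beta^2\int u^2w'\le C\int|\nabla u|^2w'$. With a cutoff we obtain
\begin{equation}\label{hardy}
\int_{\{F_0\ge E_*+2\}}\phi^2w'\le C\beta^{-2}\Bigl(\D(\phi)+\int_{\{F_0\le E_*+2\}}\phi^2w'\Bigr).
\end{equation}
The second choice of $\psi$ yields \eqref{outer}.

For the upper bound, let $K_0,\dots,K_j$ attain $D_j$. The components of the sets $\{F_0<F(K_i)+D_j\}$ that contain $K_i$ are disjoint. On the $i$-th component take the function $\min\{1,\beta(F(K_i)+D_j-F_0)\}$, extended by zero. Its energy is at most $C\beta^2e^{-\beta(F(K_i)+D_j)}$, and its squared norm is at least $c\beta^{-n}e^{-\beta F(K_i)}$.

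For the lower bound, let $1\le j\le k_0$ and put $D_{k_0}=0$. Go through the wells in order of increasing energy. Keep a well $K$ unless $h(K,K')\le F(K)+D_j$ for some well $K'$ that has already been kept. By the definition of $D_j$, at most $j$ wells are kept. Every $y$ with $F_0(y)\le E_*+2$ is joined to a kept well by a connected set on which $F_0\le\min\{F_0(y)+D_j,E_*+2\}$.

Take the grid of mesh $1/\beta$, and for each kept well fix a cube that meets it. Let $\phi$ have mean zero on these cubes. The cube $Q$ containing $y$ is joined to one of them by a chain of at most $C\beta^n$ adjacent cubes on which $w\ge ce^{-\beta(F_0(y)+D_j)}$. The Poincar\'e inequality on pairs of adjacent cubes gives $\int_Q\phi^2w\le\beta^Ce^{\beta D_j}\D(\phi)$. Summing over $Q$ and using \eqref{hardy} with $w'=w$, we get $\|\phi\|^2\le\beta^Ce^{\beta D_j}\D(\phi)$ on a subspace of codimension at most $j$.
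\end{proof}

\begin{proposition}\label{Prop:reduction}
For large $\beta$ we have $\lambda_\beta^{(k_0)}\ge\beta^{-C}$, and $\beta\lambda_\beta^{(j)}=(1+O(\eps))\,\ell_j$ for $1\le j<k_0$.
\end{proposition}

\begin{proof}
Put $\hat Z=Z_\beta(2\pi/\beta)^{n/2}$. The law of $y$ under $\mu_\beta$ has density
\[
\hat Z^{-1}e^{-\beta|y|^2/2}\int e^{-\beta U(y+z)}\,\gamma_\beta^\perp(dz).
\]
Let $y\in\Omega$. We shift $z$ by $z(y)$ and use the equation $z(y)=-\nabla_zU(y+z(y))$. By the Cameron--Martin formula, the contribution of $\mathcal Z$ to the density equals
\[
\hat Z^{-1}e^{-\beta F_0(y)}\int_{\mathcal Z-z(y)}e^{-\beta\mathcal R(z)}\,\gamma_\beta^\perp(dz).
\]
Here $\mathcal R$ is the remainder in the first-order Taylor expansion of $U$ at $y+z(y)$, so $|\mathcal R(z)|\le\frac12C_2\|z\|_B^2$. For large $n$ and $\beta$, the last integral is $1+O(\eps)$. Since $\gamma_\beta^\perp(\mathcal Z^c)\le e^{-\beta/(3\sigma^2)}$ for large $\beta$, the contribution of $\mathcal Z^c$ is negligible. Thus on $\Omega$ the density is $(1+O(\eps))\hat Z^{-1}w$, with or without the restriction to $z\in\mathcal Z$.

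\emph{Lower bound.} Let $\nu_y$ be the probability measure on $\mathcal Z$ proportional to $e^{-\beta U(y+z)}\gamma_\beta^\perp(dz)$. The set $\mathcal Z$ is convex, and the Hessian in $z$ is at least $\frac12$ on it. The Brascamp--Lieb inequality, applied to finite-dimensional approximations, gives
\begin{equation}\label{BL}
\operatorname{Var}_{\nu_y}(f)\le\frac2\beta\int\|\nabla_zf\|_H^2\,d\nu_y .
\end{equation}
For $f$ in the core, let $\bar f(y)=\int f\,d\nu_y$. Then
\[
\nabla\bar f=\int\nabla_yf\,d\nu_y-\beta\operatorname{Cov}_{\nu_y}(f,\nabla_yU).
\]
For unit vectors $e\in\R^n$ we have $\|\nabla_z\partial_eU\|_H\le C\sigma$, with $C$ independent of $n$. By \eqref{BL}, the covariance term has norm at most $C\sigma\|\nabla_zf\|_{L^2(\nu_y)}$. Since $A\le a_n$ on $\R^n$ and $A\ge a_n$ on its orthogonal complement, we get for large $n$
\[
|\sqrt A\nabla\bar f|^2\le(1+\eps)\int\|\sqrt A\nabla f\|_H^2\,d\nu_y .
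\]
Hence $\D(\bar f)\le(1+O(\eps))\beta\hat Z\mathcal E_\beta[f]$. Next, \eqref{BL} and \eqref{tail} with $O=\{|y|<R_0+1\}+\mathcal Z$ give
\[
\int f^2d\mu_\beta\le(1+O(\eps))\hat Z^{-1}\|\bar f\|^2+C\mathcal E_\beta[f].
\]
Every space of dimension $j+1$ contains an $f\ne0$ with $\ell_j\|\bar f\|^2\le\D(\bar f)$. Therefore
\[
1/\lambda_\beta^{(j)}\le(1+O(\eps))\,\beta/\ell_j+C\qquad\text{for all }j\ge1 .
\]
By Proposition~\ref{Prop:rough}, this gives both lower bounds.

\emph{Upper bound.} Let $\chi$ be a cutoff with compact support in $\Omega$ that equals $1$ on $\{F_0\le M-1\}$. Let $1\le j<k_0$, and take a space of Lipschitz functions $\phi$, of dimension $j+1$, on which $\D(\phi)\le(1+\eps)\ell_j\|\phi\|^2$. Since $D_j\le E_*-\inf F$, the right-hand side of \eqref{outer} is $o(\ell_j)\|\phi\|^2$ on this space. The functions $f=(\chi\phi)\circ\pi$ belong to the form domain, and
\[
\beta\hat Z\mathcal E_\beta[f]\le(1+O(\eps))\,\ell_j\|\phi\|^2,\qquad\hat Z\int f^2d\mu_\beta\ge(1-O(\eps))\|\phi\|^2 .\qedhere
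\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:main}]
Only the asymptotic formula remains. Fix $1\le j<k_0$. The function $F_0$ is analytic near $\overline\Omega$, so $w$ is an admissible weight with parameter $\beta$. A linear change of variables turns $\D$ into a constant multiple of a Euclidean Dirichlet integral in the unit ball. Since $\ell_j\to0$, Theorem~\ref{Th:eigen} and Proposition~\ref{Prop:reduction} apply. For every $\eps>0$ they give a positive definable function $g_\eps$ such that
\[
\varlimsup_{\beta\to\infty}\bigl|\log\bigl(\lambda_\beta^{(j)}/g_\eps(\beta)\bigr)\bigr|\le\eps .
\]
The function $\log(g_\eps/g_1)$ is definable and eventually bounded, so it converges. Hence the upper and lower limits of $\log(\lambda_\beta^{(j)}/g_1)$ are finite and differ by at most $2\eps$. As $\eps$ is arbitrary, $\lambda_\beta^{(j)}/g_1(\beta)$ converges to some $c\in(0,\infty)$. We put $p_j(\beta)=c\,g_1(\beta)e^{\beta D_j}$. The bounds on $p_j$ follow from Proposition~\ref{Prop:rough}.
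\end{proof}

\section{Examples}\label{sec5}

\noindent
Let $u$ be a polynomial of even degree at least $4$ with positive leading coefficient, and let $\ell>0$. We impose Neumann or periodic boundary conditions on $(0,\ell)$. The spaces are chosen as in \cite{BD26}, with periodic functions in the periodic case.

\subsection{Allen--Cahn}
For \eqref{AC} we take $B=C([0,\ell])$, $\|x\|_H^2=\int(|x'|^2+x^2)$ and $A=1-\Delta$. The perturbation is $U(x)=\int u_*(x(s))\,ds$ with $u_*(r)=u(r)-r^2/2$.

\begin{corollary}
For all $u$ and $\ell$, and for both boundary conditions, the conclusions of Theorem~\ref{Th:main} and Corollary~\ref{Cor:main} hold for \eqref{AC}.
\end{corollary}

\begin{proof}
The normalized trigonometric functions $e_i$ satisfy Assumption~\ref{A2}, and $\sum_ie_i(s)^2$ is bounded. The function $U$ is a continuous polynomial on $B$ and is bounded below. Since $\Delta U(x)=\int u_*''(x)\sum_ie_i^2$, we have for $\beta\ge1$
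\[
\frac{V_\beta(x)}\beta\ge\int_0^\ell\Bigl(\frac12\,x\,u_*'(x)-C|u_*''(x)|\Bigr)ds\ge-C_0 .
\]
So Assumption~\ref{A1} holds.
\end{proof}

\subsection{Cahn--Hilliard}
For \eqref{CH} with mean value $m\in\R$, we write the field as $m+x$. Now $B$ is the space of continuous functions with mean zero, $\|x\|_H^2=\int|x'|^2$, $U(x)=\int u(m+x(s))\,ds$ and $A=\Delta^2$. On the same space, the mobility $A=-\Delta$ gives the mass-conserving Allen--Cahn equation.

\begin{corollary}
For all $u$, $\ell$ and $m$, and for both boundary conditions, the conclusions of Theorem~\ref{Th:main} and Corollary~\ref{Cor:main} hold for \eqref{CH}. For $1\le j<k_0$, the ratio of $\lambda_\beta^{(j)}$ to the corresponding eigenvalue of the mass-conserving Allen--Cahn equation converges to a limit in $(0,\infty)$.
\end{corollary}

\begin{proof}
The assumptions are checked as before, with $u_*(r)=u(m+r)$. The two mobilities have the same ordered eigenbasis, so in Section~\ref{sec4} we can use the same $n$ and $F_0$ for both. The two forms $\D$ are then comparable. By Proposition~\ref{Prop:reduction} the ratio is bounded above and below, and by Theorem~\ref{Th:main} it has a limit.
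\end{proof}

\begin{remark}
Consider $u(r)=\frac14(r^2-1)^2$, $m=0$ and Neumann boundary conditions, as in \cite{BD26}. For $\ell>\pi$ the global minimizers are not constant, and they are monotone \cite{CGS}. The sign of $x(0)$ therefore splits them into two non-empty closed sets. So $k_0\ge2$, and the spectral gap obeys the sharp law of Theorem~\ref{Th:main} for every $\ell>\pi$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko, \emph{Singularities of differentiable maps, Vol.~II}, Birkh\"auser, 1988.

\bibitem{ABM} M.~Assal, J.-F. Bony and L.~Michel, \emph{Metastable diffusions with degenerate drifts}, Ann. Inst. Fourier \textbf{75} (2025), 1--33.

\bibitem{AJV} B.~Avelin, V.~Julin and L.~Viitasaari, \emph{Geometric characterization of the Eyring--Kramers formula}, Comm. Math. Phys. \textbf{404} (2023).

\bibitem{Barret} F.~Barret, \emph{Sharp asymptotics of metastable transition times for one dimensional SPDEs}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{51} (2015).

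\bibitem{BG10} N.~Berglund and B.~Gentz, \emph{The Eyring--Kramers law for potentials with nonquadratic saddles}, Markov Process. Related Fields \textbf{16} (2010).

\bibitem{BG13} N.~Berglund and B.~Gentz, \emph{Sharp estimates for metastable lifetimes in parabolic SPDEs: Kramers' law and beyond}, Electron. J. Probab. \textbf{18} (2013).

\bibitem{Bog} V.~I. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.

\bibitem{BGK} A.~Bovier, V.~Gayrard and M.~Klein, \emph{Metastability in reversible diffusion processes II: precise asymptotics for small eigenvalues}, J. Eur. Math. Soc. \textbf{7} (2005).

\bibitem{BD21} M.~Brooks and G.~Di Ges\`u, \emph{Sharp tunneling estimates for a double-well model in infinite dimension}, J. Funct. Anal. \textbf{281} (2021).

\bibitem{BD26} M.~Brooks and G.~Di Ges\`u, \emph{Eyring--Kramers asymptotics for infinite-dimensional stochastic gradient systems}, arXiv:2606.16083.

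\bibitem{CGS} J.~Carr, M.~E. Gurtin and M.~Slemrod, \emph{Structured phase transitions on a finite interval}, Arch. Rational Mech. Anal. \textbf{86} (1984).

\bibitem{Delande} L.~Delande, \emph{Sharp spectral gap for some degenerate Witten Laplacians}, arXiv:2410.21899.

\bibitem{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{DMM} L.~van den Dries, A.~Macintyre and D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. \textbf{140} (1994), 183--205.

\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~G. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{45} (2009).

\bibitem{HY} I.~Halupczok and Y.~Yin, \emph{Lipschitz stratifications in power-bounded o-minimal fields}, J. Eur. Math. Soc. \textbf{20} (2018).

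\bibitem{HKN} B.~Helffer, M.~Klein and F.~Nier, \emph{Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach}, Mat. Contemp. \textbf{26} (2004).

\bibitem{HKS} R.~Holley, S.~Kusuoka and D.~Stroock, \emph{Asymptotics of the spectral gap with applications to the theory of simulated annealing}, J. Funct. Anal. \textbf{83} (1989).

\bibitem{LNV} D.~Le Peutrec, F.~Nier and C.~Viterbo, \emph{Bar codes of persistent cohomology and Arrhenius law for $p$-forms}, arXiv:2002.06949.

\bibitem{Miclo} L.~Miclo, \emph{Comportement de spectres d'op\'erateurs de Schr\"odinger \`a basse temp\'erature}, Bull. Sci. Math. \textbf{119} (1995).

\bibitem{PW} J.~Pila and A.~J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006).

\bibitem{Ros} M.~Rosenlicht, \emph{The rank of a Hardy field}, Trans. Amer. Math. Soc. \textbf{280} (1983).

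\bibitem{WZ} Y.~Wang and L.~Zhu, \emph{An Eyring--Kramers formula for singular wells}, arXiv:2611.14603.

\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
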